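\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Galois Groups of Numbers of Small Measure]{Lehmer's Problem and Galois Groups of Numbers of Small Mahler Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lehmer's conjecture for all algebraic numbers which are solvable by radicals and, more generally, for numbers whose Galois groups have alternating composition factors of bounded degree. This follows from a nearly optimal lower bound for the height, in which the degree of the number is replaced by the degree of the largest alternating composition factor. We also show that, apart from degeneracies caused by roots of unity, the Galois group of a number of large degree $n$ and Mahler measure at most $\exp(n^{1/2-\eps})$ involves a full product of large alternating groups. The exponent $1/2$ is best possible. The result applies, in particular, to Pisot and Salem numbers of bounded size.
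\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $\alpha\ne0$ be an algebraic number of degree $n$, with minimal polynomial $a_0(X-\alpha_1)\cdots(X-\alpha_n)$ over $\Z$. Its {\it Mahler measure\/} and its {\it height\/} are
$$
M(\alpha)=|a_0|\prod_{i=1}^n\max\{1,|\alpha_i|\}
\qquad\text{and}\qquad h(\alpha)=\frac{\log M(\alpha)}{n}.
$$
By the Galois group of $\alpha$ we mean the Galois group $G$ of $\Q(\alpha_1,\ldots,\alpha_n)$ over $\Q$, regarded as a group of permutations of the conjugates.

{\it Lehmer's conjecture\/}, which goes back to a question in~\cite{Leh}, asserts that $M(\alpha)\ge c$ for an absolute constant $c>1$ unless $\alpha$ is a root of unity. Dobrowolski~\cite{Dob} has proved the weaker bound $\log M(\alpha)\gg(\log\log n/\log n)^3$, and Smyth~\cite{Smy1} has proved the conjecture for non-reciprocal numbers. We refer to~\cite{Smy2} for a survey.

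Several further cases are known under restrictions on $G$. Amoroso and Dvornicich~\cite{AmDv} treat abelian groups, and Amoroso and Zannier~\cite{AmZa} treat numbers of bounded degree over abelian extensions of fields of bounded degree. Amoroso and David~\cite{AmDa} prove the conjecture when $\#G\le n^A$ for any fixed $A$. For generators of Galois extensions, Amoroso and Masser~\cite{AmMa} obtain the much stronger bound $h(\alpha)\ge c(\eps)n^{-\eps}$.

Primitive solvable groups have polynomially bounded order~\cite{Pal,Wolf}, so they are covered by~\cite{AmDa}. A general transitive solvable group can have order exponential in $n$, and to the best of our knowledge the conjecture has been open for numbers solvable by radicals. Here we settle this case. More generally, we show that only radicals and large alternating composition factors of $G$ can make the height as small as a negative power of $n$.

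One can also reverse the question and ask for the Galois groups of numbers of bounded measure, such as the Pisot and Salem numbers in a fixed interval. The group is known to be symmetric for various trinomials, see~\cite{Gar,Osa}, and Christopoulos and McKee~\cite{ChMc} relate the group of a Salem number $\theta$ to that of $\theta+\theta^{-1}$. In general, the method of~\cite{AmDa} shows that, degenerate cases aside, $\#G$ grows faster than any power of $n$, see also~\cite{Amo}. We show that it grows factorially, and we describe the structure of $G$.

As in~\cite{AmDa,AmMa}, we apply the {\it higher-dimensional Dobrowolski theorem\/} to multiplicatively independent conjugates of $\alpha$. The idea of obtaining independence from bounds for finite groups of rational matrices is also taken from these papers. The new point is that we never pass to the splitting field. Instead we find a few independent conjugates which generate a field of small degree. They come from an orbit of a subgroup whose centraliser has small index, see Lemma~\ref{lem:cent}.

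\subsection{Notation}

We write $U\ll V$, $V\gg U$ or $U=O(V)$ if $|U|\le cV$ with a constant $c>0$. All implied constants are absolute. The letter $p$ is reserved for primes.

The cyclic, alternating and symmetric groups are $C_m$, $A_m$ and $S_m$, and $C_\Gamma(Y)$ is the centraliser of $Y$ in $\Gamma$. A {\it section\/} of a group is a quotient of a subgroup. A {\it block\/} of a transitive group is a non-empty set whose translates are pairwise equal or disjoint. For a finite group $G$, we let $a(G)$ be the largest $t\ge5$ for which $A_t$ is a composition factor of $G$, and we put $a(G)=1$ if there is no such $t$.

We call $\alpha\ne 0$ {\it non-degenerate\/} if neither $\alpha$ nor any quotient of two distinct conjugates of $\alpha$ is a root of unity. This excludes numbers such as $2^{1/n}$. In questions about Mahler measures it causes no loss of generality, see Lemma~\ref{lem:nondeg}.

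\subsection{Heights and composition factors}

Our main result is the following bound.

\begin{theorem}
\label{thm:height}
There is an absolute constant $C$ such that every non-degenerate algebraic number $\alpha$ of degree $n\ge2$ with Galois group $G$ satisfies
\begin{equation}
\label{eq:general}
h(\alpha)\ge\frac{1}{a(G)}\exp\left(-C(\log n)^{7/8}\right).
\end{equation}
If $G$ is solvable, then
\begin{equation}
\label{eq:solvable}
h(\alpha)\ge\exp\left(-C(\log n)^{3/4}\log\log(3n)\right).
\end{equation}
\end{theorem}

The factor $1/a(G)$ cannot be improved, even when $a(G)$ is a small power of $n$, see Section~\ref{sec:sharp}. The proof of~\eqref{eq:general} uses the classification of finite simple groups, while that of~\eqref{eq:solvable} does not.

The next statement has no non-degeneracy assumption.

\begin{cor}
\label{cor:Lehmer}
For any $t\ge1$ and $R\ge1$, the Mahler measures of the algebraic numbers with $a(G)\le t$ take only finitely many values in $[1,R]$. In particular, there is an absolute constant $c>1$ such that
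$$
M(\alpha)\ge c
$$
for every $\alpha\ne0$ which is solvable by radicals and is not a root of unity.
\end{cor}

\subsection{Galois groups of numbers of small measure}

Let $\alpha$ be non-degenerate. We call two of its conjugates {\it partners\/} if their product is a root of unity. Either no conjugate has a partner or each has exactly one. Let $\overline\Omega$ be the set of conjugates with partners identified, so that $\#\overline\Omega$ is $n$ or $n/2$. Let $\overline G$ be the permutation group induced by $G$ on $\overline\Omega$.

\begin{theorem}
\label{thm:group}
For every $\eps\in(0,1/2)$ there is $n_0(\eps)$ with the following property. Let $\alpha$ be non-degenerate of degree $n\ge n_0(\eps)$, with
$$
\log M(\alpha)\le n^{1/2-\eps}.
$$
Then $\overline\Omega$ splits into $r$ blocks of size $m>n^{1/2}$, with respect to which
$$
A_m^r\le\overline G\le S_m\wr S_r .
$$
Moreover,
\begin{equation}
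\label{eq:r}
r\le n^{\eps}\log M(\alpha)\qquad\text{and}\qquad
r\ll(\log M(\alpha))^2(\log n)^{36}.
\end{equation}
\end{theorem}

In particular, if $\log M(\alpha)\le n^{o(1)}$ as $n\to\infty$, then
$$
\log\#G\ge(1/2+o(1))\,n\log n.
$$
The measure of a root of a non-zero integer polynomial is at most the sum of the absolute values of its coefficients. So this applies to the non-degenerate roots of all irreducible polynomials with bounded coefficients.

Recall that a real algebraic integer $\theta>1$ is a {\it Pisot number\/} if its other conjugates lie in the open unit disc. It is a {\it Salem number\/} if they lie in the closed unit disc, with at least one on the boundary. In both cases $M(\theta)=\theta$.

\begin{cor}
\label{cor:PS}
Let $\theta$ be a Pisot or Salem number of degree $n\ge n_0(\eps)$ with $\log\theta\le n^{1/2-\eps}$, and let $G$ be its Galois group. Then there are $m>n^{1/2}$ and $r$, satisfying~\eqref{eq:r} with $\alpha=\theta$, for which the following holds.
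\begin{itemize}
\item[(i)] If $\theta$ is a Pisot number, then $n=mr$ and
$$
A_m^r\le G\le S_m\wr S_r.
$$
If, in addition, $\Q$ is the only proper subfield of $\Q(\theta)$, then $G$ is $A_n$ or $S_n$.
\item[(ii)] If $\theta$ is a Salem number, then $n=2mr$ and
$$
C_2^{n/2-1}\rtimes A_m^r\le G\le C_2^{n/2}\rtimes(S_m\wr S_r).
$$
If, in addition, $\Q$ is the only proper subfield of $\Q(\theta+\theta^{-1})$, then $G$ has index at most $4$ in $C_2\wr S_{n/2}$.
\end{itemize}
\end{cor}

In Section~\ref{sec:sharp} we show that the exponent $1/2$ in Theorem~\ref{thm:group} is best possible, and that the case $r>1$ occurs for infinitely many Pisot numbers below $6$.

\section{Preparations}

\subsection{Heights and conjugates}

Our Diophantine input is the theorem of Amoroso and David~\cite{AmDa}, in the explicit form given by Amoroso and Viada~\cite[Corollary~1.6]{AmVi}.

\begin{lemma}
\label{lem:AV}
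Let $\beta_1,\ldots,\beta_k$ be multiplicatively independent elements of a number field of degree $D$. Then
$$
h(\beta_1)\cdots h(\beta_k)\ge D^{-1}\left(1050k^5\log(3D)\right)^{-k^2(k+1)^2}.
$$
\end{lemma}

The following reduction is standard.

\begin{lemma}
\label{lem:nondeg}
If $\alpha\ne0$ is not a root of unity, then the field generated by its conjugates contains a non-degenerate number $\beta$ with $M(\beta)=M(\alpha)$.
\end{lemma}

\begin{proof}
Call two conjugates of $\alpha$ equivalent if their quotient is a root of unity. The Galois group permutes the classes transitively, so they have a common size $e$. Let $\beta$ be the product of the elements of the class of $\alpha$. Then $\beta/\alpha^e$ is a root of unity, so $h(\beta)=eh(\alpha)>0$. The conjugates of $\beta$ are the products over the $n/e$ classes, and these are distinct modulo roots of unity. Thus $\beta$ is non-degenerate of degree $n/e$, and $\log M(\beta)=nh(\alpha)$.
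\end{proof}

\subsection{Finite linear groups and simple groups}

We need the classical bounds of Minkowski, see~\cite[Lecture~I]{Ser}. A finite subgroup of $\GL_\rho(\Q)$ embeds in $\GL_\rho(\F_3)$, and the exponent of $p$ in its order is at most
$$
\sum_{i\ge0}\left\lfloor\frac{\rho}{p^i(p-1)}\right\rfloor.
$$
We use these facts in the following form.

\begin{lemma}
\label{lem:Mink}
Let $Y$ be a quotient of a finite subgroup of $\GL_\rho(\Q)$. Then $\#Y\le3^{\rho^2}$. If $p^e\mid\#Y$ with $e\ge1$, then $p\le\rho+1$ and $e\le2\rho$.
\end{lemma}

A {\it classical\/} simple group is the quotient by its centre of a group $\widetilde T$ of type $\SL$, $\mathrm{SU}$, $\mathrm{Sp}$ or $\Omega$. We write $\F_q^d$ for the natural module of $\widetilde T$, so $q$ is a square in the unitary case. Orthogonal groups of odd dimension in characteristic $2$ are regarded as symplectic groups.

The next lemma collects what we need from the classification. Part~(i) holds because every finite simple group is generated by two elements~\cite{AsGu}. Part~(ii) follows from the orders of the simple groups and of their outer automorphism groups, and from the lower bounds for the degrees of their representations, see~\cite[Sections~5.1--5.3]{KlLi}.

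\begin{lemma}
\label{lem:simple}
There is an absolute constant $c_0$ such that the following holds for every non-abelian finite simple group $T$.
\begin{itemize}
\item[(i)] We have $\#\Aut T\le(\#T)^2$.
\item[(ii)] Suppose that $T$ is not alternating and has a proper subgroup of index at most $n$. Then either $\#T\le n^{c_0}$, or $T$ is classical with $q^d\le n^{c_0}$ and $\#\Out T\le n^{c_0}$.
\end{itemize}
\end{lemma}

This allows us to pass from sections to composition factors.

\begin{lemma}
\label{lem:section}
If $t\ge5$ and $A_t$ is a section of $G\le S_n$, then $t\ll a(G)(\log n)^2$.
\end{lemma}

\begin{proof}
Being simple, $A_t$ is a section of a composition factor $T$ of $G$. If $T$ is alternating, then $t\le a(G)$. Otherwise, let $A\le G$ be minimal among the subgroups which map onto $T$, and take a point moved by $A$. By minimality, its stabiliser in $A$ maps onto a proper subgroup of $T$, and this subgroup has index at most $n$. A classical group has order at most $q^{d^2}$, so Lemma~\ref{lem:simple}(ii) gives $\log\#T\ll(\log n)^2$. It remains to note that $2^t\le\#A_t\le\#T$.
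\end{proof}

\section{Proof of Theorem~\ref{thm:height}}
\label{sec:height}

\subsection{Blocks and centralisers}

Let $L$ be the field generated by the conjugates of $\alpha$. The group $G$ acts linearly on the $\Q$-vector space $L^*\otimes_\Z\Q$, which we write additively. As $\alpha$ is non-degenerate, its conjugates have distinct non-zero images in this space. We identify the conjugates with their images, which form a $G$-orbit $\Omega$ of size $n$. Multiplicative independence then becomes linear independence, and partners become opposite vectors. The {\it rank\/} $\rk B$ of a set $B\subseteq\Omega$ is the dimension of its span.

For $k\le\rk\Omega$, let $D_k$ be the least index in $G$ of the pointwise stabiliser of $k$ linearly independent elements of $\Omega$. This index is the degree of the field which they generate, and it is at most $n^k$. Hence Lemma~\ref{lem:AV} gives
\begin{equation}
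\label{eq:Dk}
D_k\ge h(\alpha)^{-k}\left(1050k^5\log(3n^k)\right)^{-k^2(k+1)^2}.
\end{equation}
Our task is to bound $D_k$ from above.

\begin{lemma}
\label{lem:block}
Let $B\subseteq\Omega$ be a block. If $\#B\ge3^{k^2}$, then $\rk B\ge k$. If $\rk B\ge k$, then $D_k\le n(\#B)^{k-1}$.
\end{lemma}

\begin{proof}
The setwise stabiliser of $B$ acts linearly on the span of $B$ and transitively on $B$. So the first claim follows from Lemma~\ref{lem:Mink}. For the second, take independent $w_1,\ldots,w_k\in B$. The stabiliser of $w_1$ has index $n$ and preserves $B$, so the tuple $(w_2,\ldots,w_k)$ has at most $(\#B)^{k-1}$ images under it.
\end{proof}

From now on, $k$ is an integer such that
\begin{equation}
\label{eq:k}
k+1\text{ is an odd prime}\qquad\text{and}\qquad b=3^{k^2}\le n.
\end{equation}
In particular $4\le k^2\le\log n$ and $\rk\Omega\ge k$.

Fix $w\in\Omega$. The set $\Omega\cap\{w,-w\}$ is a block. Let $B_0$ be maximal among the blocks which contain it and have fewer than $b$ elements. Let $B_1$ be minimal among the blocks which properly contain $B_0$. Then
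$$
\#B_0<b\le\#B_1\qquad\text{and}\qquad\rk B_1\ge k.
$$
Let $\Sigma$ be the set of translates of $B_0$ contained in $B_1$, and put $m=\#\Sigma\ge2$. The setwise stabiliser $H$ of $B_1$ has index $n/\#B_1\le n/m$ in $G$. By the minimality of $B_1$, it induces a primitive permutation group $\Gamma$ on $\Sigma$.

The rank of a set $X\subseteq\Sigma$ is defined as the rank of the union of its members. We say that a subgroup $Y\le\Gamma$ is {\it wide\/} if it has an orbit on $\Sigma$ of rank at least $k$.

\begin{lemma}
\label{lem:cent}
If $Y\le\Gamma$ is wide, then
$$
D_k\le nb^k\,[\Gamma:C_\Gamma(Y)].
$$
\end{lemma}

\begin{proof}
Let $X=Yx$ be an orbit of rank at least $k$, and choose independent vectors $w_1,\ldots,w_k$ in the union of its members. An element of $C_\Gamma(Y)$ which fixes $x$ fixes every point of $X$. Such elements form a subgroup of index at most $m[\Gamma:C_\Gamma(Y)]$ in $\Gamma$. Its preimage in $H$ has index at most $n[\Gamma:C_\Gamma(Y)]$ in $G$. This preimage preserves each member of $X$, so the tuple $(w_1,\ldots,w_k)$ has at most $b^k$ images under it.
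\end{proof}

\begin{lemma}
\label{lem:wide}
Let $X\subseteq\Sigma$ be an orbit of $Y\le\Gamma$, and let $Y^X$ be the permutation group induced on it. Each of the following conditions implies that $Y$ is wide:
\begin{itemize}
\item[(i)] $X=\Sigma$;
\item[(ii)] $\#Y^X\ge b$;
\item[(iii)] $\#Y^X$ is divisible by a prime $p>k$;
\item[(iv)] $\#Y^X$ is divisible by $p^{2k}$ for some prime $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Part~(i) holds since $\rk B_1\ge k$. The preimage of $Y$ in $H$ acts linearly on the span of the members of $X$, and an element which acts trivially on this span acts trivially on $X$. Thus $Y^X$ is a quotient of a finite subgroup of $\GL_\rho(\Q)$, where $\rho=\rk X$. Parts~(ii)--(iv) now follow from Lemma~\ref{lem:Mink}.
\end{proof}

Fix a minimal normal subgroup $N$ of $\Gamma$. It is transitive on $\Sigma$, because $\Gamma$ is primitive. We look for wide subgroups inside $N$.

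\subsection{The abelian case}

\begin{lemma}
\label{lem:ab}
If $N$ is abelian, then there is a wide subgroup $Y$ with
$$
[\Gamma:C_\Gamma(Y)]\le n^{O(\log k)}(\log n)^{O(k^4)}.
$$
\end{lemma}

\begin{proof}
Here $N\cong\F_p^d$ acts regularly on $\Sigma$, so $m=p^d$. An element of $N$ has at most $m$ conjugates in $\Gamma$. Hence
\begin{equation}
\label{eq:abcent}
[\Gamma:C_\Gamma(Y)]\le m^u
\quad\text{if $Y\le N$ is generated by $u$ elements.}
\end{equation}
Define the integer $s$ by $k^2\le2^s<2k^2$.

If $p>k$, any subgroup of $N$ of order $p$ is wide by Lemma~\ref{lem:wide}(iii), and its centraliser has index at most $n$. If $p\le k$ and $d<2^s$, we take $Y=N$. This group is wide by Lemma~\ref{lem:wide}(i), and its centraliser has index at most $p^{d^2}\le k^{4k^4}$.

So we may assume that $d\ge2^s$. By~\eqref{eq:abcent}, it is enough to find a wide subgroup of $N$ generated by at most $s$ elements.

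Extend scalars to the real numbers, and choose an $H$-invariant inner product on the span of $B_1$. For $x\in\Sigma$, let $P_x$ be the orthogonal projection onto the span of $x$. We have $gP_xg^{-1}=P_{gx}$ for $g\in H$. Therefore the complex span of the operators $P_x$ is a representation of $\Gamma$.

By primitivity, the $P_x$ are either all equal or pairwise distinct. If they are all equal, then $\rk B_0=\rk B_1\ge k$ and the trivial group is wide. Suppose that they are distinct, and fix $x\in\Sigma$. We identify the characters of $N$ with the linear forms $N\to\F_p$ and write
$$
P_x=\sum_{\xi\in\Xi}Q_\xi,
$$
where $Q_\xi$ is a non-zero eigenvector of $N$ with character $\xi$. The stabiliser of $P_x$ in $N$ is trivial, so $\Xi$ spans the dual space of $N$. Thus $\Xi$ contains linearly independent forms $\xi_1,\ldots,\xi_{2^s}$. We can therefore choose $v_1,\ldots,v_s\in N$ so that the vectors
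$$
\left(\xi_i(v_1),\ldots,\xi_i(v_s)\right),\qquad i=1,\ldots,2^s,
$$
run through $\{0,1\}^s$.

Put $Y=\langle v_1,\ldots,v_s\rangle$ and $X=Yx$. The forms $\xi_i$ restrict to $2^s$ distinct characters of $Y$. The corresponding $Y$-isotypic components of $P_x$ are non-zero, since the $Q_\xi$ are linearly independent. These components lie in the span of the operators $P_y$ with $y\in X$, so this span has dimension at least $2^s$.

On the other hand, each of these operators maps into the span of the members of $X$ and vanishes on its orthogonal complement. Hence
$$
(\rk X)^2\ge2^s\ge k^2,
$$
and $Y$ is wide.
\end{proof}

\subsection{The non-abelian case}

If $N$ is not abelian, then
$$
N=T_1\times\cdots\times T_j,
$$
where the factors are isomorphic to a non-abelian simple group $T$ and are permuted by $\Gamma$. If $T$ is an alternating group, we let $t\ge5$ be its degree. In all other cases, including that of abelian $N$, we put $t=1$.

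\begin{lemma}
\label{lem:nonab}
If $N$ is not abelian, then there is a wide subgroup $Y$ with
$$
[\Gamma:C_\Gamma(Y)]\le t^k\,n^{O(\sqrt k)}(\log n)^{O(k^4)}.
$$
\end{lemma}

\begin{proof}
We first bound $j$. Fix $x\in\Sigma$. Since $N$ is transitive, we can number the factors so that the orbits $X_i=T_1\cdots T_i\,x$ satisfy
$$
\{x\}=X_0\subsetneq X_1\subsetneq\cdots\subsetneq X_u=\Sigma
$$
for some $u\le j$. Each $X_{i+1}$ is a disjoint union of translates of $X_i$, so $\#X_i\ge2^i$ for $i\le u$. The group $T_{u+1}\cdots T_j$ centralises a transitive group and hence acts freely. Thus $2^u\le m$ and $2^{j-u}\le m$, so $j\ll\log n$.

The normaliser of $T_i$ has index at most $j$ in $\Gamma$, and its quotient by $C_\Gamma(T_i)$ embeds in $\Aut T$. By Lemma~\ref{lem:simple}(i),
\begin{equation}
\label{eq:centT}
[\Gamma:C_\Gamma(T_i)]\le j(\#T)^2.
\end{equation}
If $Y\le T_1$, then $C_\Gamma(Y)$ contains $C_\Gamma(T_1)C_{T_1}(Y)$, and so
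\begin{equation}
\label{eq:centY}
[\Gamma:C_\Gamma(Y)]\le j\cdot\#\Out T\cdot[T_1:C_{T_1}(Y)].
\end{equation}
Note also that $T$ has a proper subgroup of index at most $n$, as $T_1$ acts non-trivially on $\Sigma$.

Put $s=\lceil2\sqrt k\,\rceil+1$, so that $s\ge4$ and $s(s-1)/2\ge2k$. We distinguish four cases.

\smallskip
{\it Case 1: $\#T<b$.} Let $i=\min\{u,2k^2\}$ and $Y=T_1\cdots T_i$. Either $X_i=\Sigma$ or $\#X_i\ge4^{k^2}>b$, so $Y$ is wide by parts~(i) and~(ii) of Lemma~\ref{lem:wide}. By~\eqref{eq:centT},
$$
[\Gamma:C_\Gamma(Y)]\le(jb^2)^{2k^2}\le(\log n)^{O(k^4)}.
$$

\smallskip
{\it Case 2: $b\le\#T\le n^{c_0(2s+1)}$.} The simple group $Y=T_1$ acts faithfully on each of its non-trivial orbits. So it is wide by Lemma~\ref{lem:wide}(ii), and the required bound follows from~\eqref{eq:centT}.

\smallskip
{\it Case 3: $T\cong A_t$ and $\#T\ge b$.} Since $k!<b$, we have $k+1\le t\le n$. Let $Y\le T_1$ be generated by a cycle of length $k+1$ in $A_t$. By~\eqref{eq:k}, the group $Y$ has prime order $k+1$. It is wide by Lemma~\ref{lem:wide}(iii), applied to any non-trivial orbit. There are at most $t^{k+1}$ cycles of this length, and $\#\Out T\le4$. So~\eqref{eq:centY} gives
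$$
[\Gamma:C_\Gamma(Y)]\le4jt^{k+1}\le4jnt^k.
$$

\smallskip
{\it Case 4: none of the above holds.} Then $T$ is not alternating and $\#T>n^{c_0(2s+1)}$. By Lemma~\ref{lem:simple}(ii), the group $T$ is classical, with $q^d\le n^{c_0}$ and $\#\Out T\le n^{c_0}$. As $\#T\le q^{d^2}$, we have $d\ge2s+2$. Let $p$ be the characteristic of $\F_q$.

There is a decomposition $\F_q^d=U\oplus U'$ with $\dim U=2s$, and a copy of $\SL_s(\F_p)$ in $\widetilde T$ which preserves $U$ and acts trivially on $U'$. This is clear if $\widetilde T=\SL_d(\F_q)$. In the other cases the Witt index is at least $(d-2)/2\ge s$. We then take $U=U_1\oplus U_2$, where $U_1$ and $U_2$ are totally singular subspaces of dimension $s$ in duality, and $U'=U^\perp$. We let $\SL_s(\F_p)$ act naturally on $U_1$ and by the inverse transpose on $U_2$. This gives a perfect group of isometries, which therefore lies in $\widetilde T$.

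Let $Y\ne1$ be the image of this subgroup in $T_1$. On a non-trivial orbit, $Y$ induces a non-trivial quotient of $\SL_s(\F_p)$. The proper normal subgroups of $\SL_s(\F_p)$ are central, of order prime to $p$. Hence the order of this quotient is divisible by $p^{s(s-1)/2}$, and $Y$ is wide by Lemma~\ref{lem:wide}(iv).

The elements of $\widetilde T$ which fix $U$ pointwise and preserve $U'$ commute with our copy of $\SL_s(\F_p)$. A basis of $U$ has at most $q^{2sd}$ images under $\widetilde T$, and so has the subspace $U'$. Therefore
$$
[T_1:C_{T_1}(Y)]\le q^{4sd}\le n^{4c_0s},
$$
and the required bound follows from~\eqref{eq:centY}.
\end{proof}

\subsection{Concluding the proof}

Under~\eqref{eq:k}, the inequality~\eqref{eq:Dk} gives
\begin{equation}
\label{eq:hD}
h(\alpha)\ge D_k^{-1/k}(\log n)^{-O(k^3)}.
\end{equation}
Combining this with Lemmas~\ref{lem:cent}, \ref{lem:ab} and~\ref{lem:nonab}, we obtain
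\begin{equation}
\label{eq:main}
h(\alpha)\ge t^{-1}n^{-O(1/\sqrt k)}(\log n)^{-O(k^3)}.
\end{equation}
If $G$ is solvable, then $N$ is abelian, and Lemma~\ref{lem:ab} gives the better bound
\begin{equation}
\label{eq:mainsolv}
h(\alpha)\ge n^{-O((\log k)/k)}(\log n)^{-O(k^3)}.
\end{equation}

Let $n$ be large. By Bertrand's postulate, there is $k$ satisfying~\eqref{eq:k} with
$$
(\log n)^{1/4}\le k\le3(\log n)^{1/4}.
$$
If $t>1$, then $A_t$ is a section of $G$. So in all cases $t\ll a(G)(\log n)^2$, by Lemma~\ref{lem:section}. Now~\eqref{eq:main} gives~\eqref{eq:general}, and~\eqref{eq:mainsolv} gives~\eqref{eq:solvable}. For the finitely many remaining values of $n$, we use Lemma~\ref{lem:AV} with $k=1$ and increase $C$. This proves Theorem~\ref{thm:height}.

\begin{proof}[Proof of Corollary~\ref{cor:Lehmer}]
Let $t$ and $R$ be as in the statement. Suppose that $\alpha\ne0$ is not a root of unity, $a(G)\le t$ and $M(\alpha)\le R$. Take $\beta$ as in Lemma~\ref{lem:nondeg}, and let $\nu$ be its degree. The Galois group of $\beta$ is a quotient of $G$, so its composition factors are among those of $G$. If $\nu\ge2$, Theorem~\ref{thm:height} gives
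$$
\log R\ge\nu h(\beta)\ge\frac{\nu}{t}\exp\left(-C(\log\nu)^{7/8}\right).
$$
Thus $\nu$ is bounded in terms of $t$ and $R$. By Northcott's theorem there are finitely many possibilities for $\beta$, and hence for $M(\alpha)=M(\beta)$. All these values exceed $1$ by Kronecker's theorem. The last assertion follows since $a(G)=1$ for solvable $G$.
\end{proof}

\section{Proof of Theorem~\ref{thm:group}}

\subsection{A gap in the sizes of blocks}

We keep the notation of Section~\ref{sec:height}, and assume throughout that $n$ is large in terms of $\eps$. The hypothesis says that $h(\alpha)\le n^{-1/2-\eps}$. Put
$$
Z=\frac{n^{-\eps/2}}{h(\alpha)}\ge n^{1/2+\eps/2}.
$$
Fix $k$, depending only on $\eps$, such that $k+1$ is an odd prime, $1/k\le\eps/4$, and the term $O(1/\sqrt k)$ in~\eqref{eq:main} is at most $\eps/4$. Then~\eqref{eq:main} gives
\begin{equation}
\label{eq:t}
t\ge Z.
\end{equation}

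\begin{lemma}
\label{lem:gap}
Every block $B\subseteq\Omega$ of rank at least $2$ has at least $Z$ elements.
\end{lemma}

\begin{proof}
By~\eqref{eq:Dk},
\begin{equation}
\label{eq:D2}
D_2\gg h(\alpha)^{-2}(\log n)^{-36}\ge n^{1+2\eps}(\log n)^{-36}.
\end{equation}
Since $D_2\le n\#B$ by Lemma~\ref{lem:block}, and $b$ depends only on $\eps$, we have $\#B\ge b$. Now Lemma~\ref{lem:block} gives $D_k\le n(\#B)^k$. Hence, by~\eqref{eq:hD},
$$
\#B\ge h(\alpha)^{-1}n^{-1/k}(\log n)^{-O(k^3)}\ge Z,
$$
as claimed.
\end{proof}

Two proportional elements of $\Omega$ are equal or opposite, since a rational eigenvalue of an element of $G$ is $\pm1$. As $\#B_0<b<Z$, Lemma~\ref{lem:gap} shows that $B_0=\Omega\cap\{w,-w\}$. Thus $\overline\Omega$ is the set of all translates of $B_0$, and $\Sigma$ is a block of $\overline G$. Let $\Sigma_1=\Sigma,\Sigma_2,\ldots,\Sigma_r$ be its translates.

\subsection{The action on one block}

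By~\eqref{eq:t}, we have $N\cong A_t^j$ and
$$
m\le n<\binom t2.
$$
For large $t$, the only proper subgroups of $A_t$ of index less than $\binom t2$ are the point stabilisers, see~\cite[Theorem~5.2A]{DiMo}. The orbits of $T_1$ on $\Sigma$ have a common size, greater than $1$, since $T_1$ is normal in the transitive group $N$. Hence they all have size $t$, and $T_1$ induces the alternating group on each of them.

Suppose that $j\ge2$. The group $T_2$ permutes the $m/t<t$ orbits of $T_1$, and so it preserves each of them. On each orbit it centralises $A_t$, and hence acts trivially. This is impossible, so $j=1$. Therefore
$$
m=t\qquad\text{and}\qquad A_m\le\Gamma\le S_m.
$$
In particular $m>n^{1/2}$, and
\begin{equation}
\label{eq:rsmall}
r\le n/Z=n^{\eps/2}\log M(\alpha)\le n^{1/2-\eps/2}.
\end{equation}
This gives the first bound in~\eqref{eq:r}. The block $B_1$ has $n/r$ elements and rank at least $2$, so $D_2\le n^2/r$ by Lemma~\ref{lem:block}. Comparing this with the first inequality in~\eqref{eq:D2}, we obtain the second bound in~\eqref{eq:r}.

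\subsection{Concluding the proof}

Clearly $\overline G\le S_m\wr S_r$, and it remains to show that $A_m^r\le\overline G$. Let $K$ be the kernel of the action of $\overline G$ on $\{\Sigma_1,\ldots,\Sigma_r\}$. Its index is at most $r!<\#A_m$, so it acts non-trivially on $\Sigma_1$. The group which it induces there is normal in $\Gamma$ and thus contains $A_m$. The same holds for every $\Sigma_i$. Hence the commutator subgroup $K'$ lies in $A_m^r$ and maps onto each factor. It is also normal in $\overline G$.

A subgroup of a product of perfect groups which maps onto every pair of factors is the whole product, see~\cite[Lemma~5.2.2]{Rib}. So if $K'\ne A_m^r$, then by Goursat's lemma its image in some pair of factors is the graph of an isomorphism. As $m>6$, this isomorphism is induced by a bijection between the two blocks. Thus there are distinct points $x,y\in\overline\Omega$ with the same stabiliser in $K'$.

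Since $K'$ is normal in $\overline G$, the set
$$
\{z\in\overline\Omega~:~K'_z=K'_x\}
$$
is a block of $\overline G$. It contains $x$ and $y$. It meets each $\Sigma_i$ at most once, because distinct points have distinct stabilisers in $A_m$. Its preimage in $\Omega$ is therefore a block of rank at least $2$ with at most $2r$ elements. By~\eqref{eq:rsmall}, this contradicts Lemma~\ref{lem:gap}. So $K'=A_m^r$, and Theorem~\ref{thm:group} is proved.

\begin{proof}[Proof of Corollary~\ref{cor:PS}]
The number $\theta$ is non-degenerate, since no other conjugate has absolute value $\theta$. So Theorem~\ref{thm:group} applies.

Let $\theta$ be a Pisot number. If its conjugates had partners, half of them would lie outside the unit circle, which is impossible for $n>2$. Thus $\overline G=G$, and we obtain the inclusions in~(i).

Let $\theta$ be a Salem number. Its conjugates form $n/2$ pairs of mutually inverse numbers, and these are the pairs of partners. So $G\le C_2^{n/2}\rtimes\overline G$. We now argue as in~\cite{ChMc}. Complex conjugation interchanges the two members of every pair except $\{\theta,\theta^{-1}\}$, which it fixes pointwise. The products of two of its conjugates in $G$ generate the subgroup $E\cong C_2^{n/2-1}$ of vectors of even weight in $C_2^{n/2}$. The quotient $G/E$ is a subgroup of $C_2\times\overline G$ which maps onto $\overline G$. Since $A_m^r$ is perfect, the commutator subgroup of $G/E$ contains $\{1\}\times A_m^r$. Hence $E\rtimes A_m^r\le G$, and we obtain the inclusions in~(ii).

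Finally, the blocks $\Sigma_i$ correspond to a proper subfield of degree $r$ of $\Q(\theta)$ in the first case, and of $\Q(\theta+\theta^{-1})$ in the second. If $\Q$ is the only proper subfield, then $r=1$, and the remaining claims follow.
\end{proof}

\section{Concluding Comments}

\subsection{Sharpness of the results}
\label{sec:sharp}

Let $t\ge5$ and let $\beta_1,\ldots,\beta_t$ be the roots of $X^t-X-1$. This polynomial has Galois group $S_t$, see~\cite{Osa}, and $h(\beta_i)\le(\log3)/t$. The multiplicative relations among the $\beta_i$ span a proper $S_t$-invariant subspace of $\Q^t$ which contains $(1,\ldots,1)$. So they span exactly the line through this vector.

It follows that for fixed $s$ and $t>2s$ the number
$$
\alpha=\beta_1\beta_2^2\cdots\beta_s^s
$$
is non-degenerate of degree $n=t(t-1)\cdots(t-s+1)$. It satisfies
$$
a(G)=t\sim n^{1/s}\qquad\text{and}\qquad h(\alpha)\le\frac{s^2\log3}{a(G)}.
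$$
Thus~\eqref{eq:general} is sharp up to a factor $n^{o(1)}$.

Similarly, $\alpha=\beta_1\beta_2$ is non-degenerate of degree $n=\binom t2$, and
$$
\log M(\alpha)\le(t-1)\log3<2n^{1/2}.
$$
Here $\log\#G\ll n^{1/2}\log n$, while the conclusion of Theorem~\ref{thm:group} implies that $\log\#G\gg n\log n$. So the exponent $1/2$ in that theorem cannot be increased.

Finally, for $m\ge2$ consider the polynomial
$$
X^m-(3+2\sqrt2)X^{m-1}+1+\sqrt2.
$$
It has a root $\theta\in(1,6)$, and by Rouch\'e's theorem its other roots lie in the open unit disc. So do all the roots of its conjugate over $\Q$. The product of the two polynomials is monic with constant term $-1$, and it has only one root outside the open unit disc. It is therefore irreducible over $\Q$. Hence $\theta$ is a Pisot number of degree $2m$ with $\sqrt2\in\Q(\theta)$, and one cannot always take $r=1$ in Corollary~\ref{cor:PS}.

\subsection{The remaining cases}

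Our results do not prove Lehmer's conjecture in full, but they show what a sequence of counterexamples would have to look like. By Lemma~\ref{lem:nondeg} and~\cite{Smy1}, its terms $\alpha$ can be taken non-degenerate and reciprocal, and their degrees $n$ tend to infinity. By Theorem~\ref{thm:group}, the Galois group of $\alpha+\alpha^{-1}$ then contains $A_m^r$, where $mr=n/2$ and $r\ll(\log n)^{36}$. For such groups, any fixed number $k$ of independent conjugates generate a field of degree $n^{k+o(1)}$, and our method gives nothing further.

We also do not know whether $r$ can be bounded in terms of $M(\alpha)$ alone, and the method does not distinguish between $A_n$ and $S_n$ in Corollary~\ref{cor:PS}.

\end{document}
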